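\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbD}{{\mathbb{D}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\veps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\diam}{diam}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title{The Lee--Yang Circle as a Natural Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d\geq2$, and at all low temperatures outside a set of capacity zero, the pressure of the Ising model has no analytic continuation across any arc of the Lee--Yang circle. The density of zeros is then of Gevrey order exactly $d/(d-1)$ on every arc. The tool is a gap theorem for families of series, which detects natural boundaries up to which the function is smooth.
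\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Breuer and Simon \cite{BS}, and before them Agmon \cite{Agmon}, showed that many natural boundaries of power series come from a hard edge in the sequence of coefficients. The boundaries found in \cite{BS} are violent ones: the function is not even $L^1$ bounded near any arc. In this paper, we carry the idea of a hard edge over to functions that are $C^\infty$ up to the circle. We then apply it to an old question of statistical mechanics, namely, whether the pressure of the Ising model can be continued through the Lee--Yang circle.

Fix $d\geq2$ and put
\begin{equation}\label{1.1}
\kappa=\frac{d}{d-1}
\end{equation}
For a finite set $A\subset\bbZ^d$, let $\abs{\partial A}$ be the number of nearest neighbor bonds with exactly one end in $A$. Give spin configurations the weight $\exp(\beta\sum\sigma_x\sigma_y+h\sum\sigma_x)$, and let $u=e^{-2\beta}$, $z=e^{-2h}$. The partition function in a finite set $\Lambda$ with plus boundary conditions, divided by the weight of the all plus configuration, is
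\begin{equation}\label{1.2}
Z_\Lambda(z,u)=\sum_{A\subset\Lambda}z^{\abs{A}}u^{\abs{\partial A}}
\end{equation}
By the theorem of Lee and Yang \cite{LY}, if $0<u<1$, then $Z_\Lambda$ has no zeros in $\bbD=\{z\mid\abs{z}<1\}$, and the limit along cubes
\begin{equation}\label{1.3}
p(z,u)=\lim_{\Lambda\uparrow\bbZ^d}\frac{\log Z_\Lambda(z,u)}{\abs{\Lambda}}=\int\log(1-ze^{-i\theta})\,d\mu_u(\theta)
\end{equation}
is analytic in $\bbD$. Apart from the term $d\beta+h$, this is the pressure. The probability measure $\mu_u$ is the limiting distribution of the Lee--Yang zeros. A spectral theorist will recognize \eqref{1.3} as a Thouless formula, with $\mu_u$ as the density of states.

A continuation of $p$ to real $z>1$ would describe the metastable phase. Andreev \cite{And}, Fisher \cite{Fisher}, and Langer \cite{Langer} argued from droplet models that $z=1$ is an essential singularity. Langer proposed to go around this point through complex $z$, and to read the nucleation rate from the imaginary part so obtained. The first prediction was proved by Isakov \cite{Isakov}: at low temperature, the $k$-th derivative at $z=1$ grows like $(k!)^\kappa$. Friedli and Pfister \cite{FP} extended this to a large class of first order transitions.

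These results concern one point, and leave open whether one can go around it. Droplet models do not decide the matter (see Penrose \cite{Pen}). The series $\sum\exp(-n^{1/\kappa})z^n$ continues to the plane slit along $[1,\infty)$. If one keeps only cubical droplets, one gets $\sum u^{2dm^{d-1}}z^{m^d}$, which has a natural boundary by Fabry's gap theorem. Continuation through the imaginary $h$ axis is a standard assumption in Ising field theory \cite{FZ}, while McCoy and his collaborators have raised the possibility of natural boundaries on the lattice \cite{AJJMM,MM}. Biskup et al.\ \cite{BBCKK} located the zeros at low temperature with great precision. So far as we know, however, $z=1$ has been the only point of the circle known to be singular there.

Our main result is:

\begin{theorem}\label{T1.1}
For each $d\geq2$, there are $\beta_0<\infty$ and a set $E\subset(\beta_0,\infty)$ of logarithmic capacity zero so that, for every $\beta>\beta_0$ not in $E$, the unit circle is a natural boundary for $p(\,\cdot\,,e^{-2\beta})$.
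\end{theorem}

At these temperatures, then, the metastable phase cannot be reached by analytic continuation along any path. Since $E$ contains no interval, we also get a statement with no exceptional set:

\begin{corollary}\label{C1.2}
As a function of the two variables $z$ and $\beta$, the pressure has no analytic continuation to a neighborhood of any point with $\abs{z}=1$ and $\beta>\beta_0$.
\end{corollary}

We can also say exactly how smooth the boundary values are. For $s\geq1$, the Gevrey class $G^s(J)$ consists of the smooth functions on an open interval $J$ which obey $\abs{f^{(k)}}\leq C^{k+1}(k!)^s$ on each compact subinterval. Thus $G^1$ is the class of real analytic functions.

\begin{theorem}\label{T1.3}
For every $\beta>\beta_0$, we have $d\mu_u=g_u(\theta)\,d\theta$, where $g_u$ is strictly positive and lies in $G^\kappa(\bbR)$. If $\beta\notin E$, there is no interval $J$ and no $s<\kappa$ with $g_u\in G^s(J)$.
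\end{theorem}

\begin{remarks}
1. So the exponent that Isakov found at $z=1$ occurs on every arc.

\smallskip
2. A set of capacity zero has Hausdorff dimension zero. We expect that $E$ can be taken empty, but we do not prove this. Our method also says nothing about temperatures near the critical one, or about the scaling limit.
\end{remarks}

The model for our proof is \cite[Thm.~1.6]{BS}: if a bounded sequence has terms of size one standing next to longer and longer runs of zeros, then its power series has a natural boundary. The Taylor coefficients of $p$ in $z$ tend to zero, and no such runs are visible in them. But suppose we expand in $u$ instead. The coefficient of $u^L$ is a polynomial in $z$ whose degree is governed by the isoperimetric problem. When $L$ is the surface area of a cube, the degree is of order $L^\kappa$, and the top coefficient counts cubes. This is a hard edge. The next theorem says that such an edge survives summation over $L$.

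\begin{theorem}\label{T1.4}
Let $\kappa>1$ be any real number. Let $A_L$ be trigonometric polynomials with $\norm{A_L}_\infty\leq MR^{-L}$, and set
\begin{equation}\label{1.4}
F(t,u)=\sum_{L=0}^\infty A_L(t)u^L\qquad \abs{u}<R
\end{equation}
Suppose there is $c>0$ so that, for infinitely many $L$, the degree $D_L$ of $A_L$ obeys $D_L\geq cL^\kappa$ and the coefficient of $e^{iD_Lt}$ has modulus at least $c^L$. Then for all $u$ outside a set of capacity zero, there is no interval $J$ and no $s<\kappa$ with $F(\,\cdot\,,u)\in G^s(J)$.
\end{theorem}

\begin{remarks}
1. Some exceptional set is needed, as one sees by multiplying $F$ by $u-u_1$. Exceptional sets of capacity zero are familiar from the theory of Hartogs series, and the potential theory we use is the standard one from that subject.

\smallskip
2. The growth of droplets has recently been used by Luo and Tian \cite{LT1,LT2} to obstruct closed form solutions of the Ising model in a field and to prove differential transcendence. That is a different kind of conclusion, since differential transcendence does not imply a natural boundary.
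\end{remarks}

Theorem~\ref{T1.4} cannot be applied to $p$ itself. For complex $u$, the zeros leave the unit circle, and we have no exponential bound there on the coefficients of $u^L$. The remedy is to follow the zeros as they move. Let
\begin{equation}\label{1.5}
N_u(\theta)=\theta-2\Ima p(e^{i\theta},u)
\end{equation}
which is the integrated density of zeros, times $2\pi$. Its inverse function gives the position of a zero in terms of its rank, and this does have a convergent expansion.

\begin{theorem}\label{T1.5}
There are $R>0$ and real trigonometric polynomials $A_L$, $L\geq1$, with the following properties.
\begin{enumerate}
\item[(i)] $\norm{A_L}_\infty\leq R^{-L}$.
\item[(ii)] $A_L$ has degree at most $(L/2d)^\kappa$. If $L=2dm^{d-1}$, the coefficient of $e^{im^dt}$ has modulus at least $1$.
\item[(iii)] For $0<u<R$, $p(\,\cdot\,,u)$ extends continuously to $\overline{\bbD}$, and for all real $t$,
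\begin{equation}\label{1.6}
N_u\Bigl(t+\sum_{L=1}^\infty A_L(t)u^L\Bigr)=t
\end{equation}
\end{enumerate}
\end{theorem}

The view of Lee--Yang zeros as moving along curves parametrized by temperature is central to the work of Bleher, Lyubich, and Roeder \cite{BLR} on a hierarchical lattice. Our construction uses the contour method of Pirogov and Sinai \cite{PS}, with an induction of the kind found in \cite{BI,FP,Isakov}.

Section~\ref{s2} contains the proof of Theorem~\ref{T1.4} and needs no statistical mechanics. In Section~\ref{s3}, we set up contours and the cluster expansion. In Section~\ref{s4}, we construct the motion of the zeros, and in Section~\ref{s5}, we find the hard edge, completing the proof of Theorem~\ref{T1.5}. Theorems~\ref{T1.1} and \ref{T1.3} are deduced in Section~\ref{s6}.

\section{Hard Edges}\label{s2}

In this section, we prove Theorem~\ref{T1.4}. We use the following standard facts about $G^s$ for $s>1$ (see \cite{Rod}). It is an algebra and contains compactly supported cutoff functions. The Fourier transform of a compactly supported $G^s$ function is $O(\exp(-c\abs{y}^{1/s}))$. A periodic function is in $G^s(\bbR)$ if and only if its Fourier coefficients are $O(\exp(-c\abs{n}^{1/s}))$ for some $c>0$.

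Fix $s>1$ and $\chi\in G^s(\bbR)$, supported in $(\frac12,\frac32)$, with $\chi(1)=1$. For continuous $2\pi$-periodic $f$, define
\begin{equation}\label{2.1}
(\Pi_Df)(t)=\sum_n\chi\Bigl(\frac nD\Bigr)\hat f(n)e^{int}=\int_\bbR f(t-y)\,Dk(Dy)\,dy
\end{equation}
where $k(y)=\frac1{2\pi}\int\chi(\xi)e^{i\xi y}\,d\xi$. With $C_0=\int\abs{k}$, we have
\begin{equation}\label{2.2}
\norm{\Pi_Df}_\infty\leq C_0\norm{f}_\infty
\end{equation}
Let $J$ be an open interval of length less than $2\pi$, and let $I\subset J$ be a compact interval of length $2\pi\omega>0$.

\begin{lemma}\label{L2.1}
If $f\in G^s(J)$, there are $C,c>0$ so that for all $D\geq1$,
\begin{equation}\label{2.3}
\sup_I\,\abs{\Pi_Df}\leq C\exp(-cD^{1/s})
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi$ be a periodic $G^s$ cutoff, supported in $J$ modulo $2\pi$ and equal to $1$ within distance $\delta>0$ of $I$. Then $\psi f\in G^s(\bbR)$, so the sum in \eqref{2.1} gives \eqref{2.3} for $\psi f$. For $(1-\psi)f$ and $t\in I$, the integral in \eqref{2.1} runs over $\abs{y}\geq\delta$, and the decay of $k$ gives the same bound.
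\end{proof}

\begin{lemma}\label{L2.2}
Let $T$ be a trigonometric polynomial of degree $D\geq1$. Then
\begin{equation}\label{2.4}
\abs{\hat T(D)}\leq\bigl(\sup_I\,\abs{\Pi_DT}\bigr)^{\omega}\bigl(C_0\norm{T}_\infty\bigr)^{1-\omega}
\end{equation}
\end{lemma}

\begin{proof}
No frequency above $D$ occurs in $T$. Hence $(\Pi_DT)(t)=e^{iDt}q(e^{-it})$, where $q$ is a polynomial with $q(0)=\hat T(D)$. Now $\log\abs{q(0)}$ is at most the average of $\log\abs{q}$ over the unit circle. Split the average into the arc corresponding to $I$ and its complement, and use \eqref{2.2} on the latter.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.4}]
The classes $G^s$ increase with $s$, and a countable union of sets of capacity zero has capacity zero. So it suffices to treat one $s\in(1,\kappa)$ and one interval $J$. Let $L$ run through the indices in the hypothesis. By Lemma~\ref{L2.2}, there are points $t_L\in I$ and a constant $C_1$ so that
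\begin{equation}\label{2.5}
\abs{(\Pi_{D_L}A_L)(t_L)}\geq e^{-C_1L}
\end{equation}
Define
\begin{equation}\label{2.6}
H_L(u)=\bigl(\Pi_{D_L}F(\,\cdot\,,u)\bigr)(t_L)\qquad v_L(u)=\frac1L\log\abs{H_L(u)}
\end{equation}
By \eqref{2.2}, the $H_L$ are analytic and locally uniformly bounded in $\abs{u}<R$. So the $v_L$ are subharmonic and locally uniformly bounded above. The coefficient of $u^L$ in $H_L$ is the number in \eqref{2.5}, so Cauchy's estimate gives
\begin{equation}\label{2.7}
\max_{\abs{u}=R/2}v_L(u)\geq\log(R/2)-C_1
\end{equation}

Let $v=\limsup v_L$. By \eqref{2.7} and Hartogs' lemma, $v$ is not identically $-\infty$. By the Brelot--Cartan theorem, $v$ agrees, off a set of capacity zero, with its upper regularization, which is subharmonic (for both facts, see \cite[Sect.~3.4]{Ran}). Hence $\{u\mid v(u)=-\infty\}$ has capacity zero.

If $F(\,\cdot\,,u)\in G^s(J)$, then Lemma~\ref{L2.1} gives $v_L(u)\leq C-c'L^{\kappa/s-1}$ with $c'>0$. Since $s<\kappa$, we get $v(u)=-\infty$.
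\end{proof}

\begin{example}\label{E2.3}
Sum $u^{\text{perimeter}}z^{\text{area}}$ over the self-avoiding polygons on $\bbZ^2$, up to translation. This is the lattice vesicle model; see \cite{PO}. The coefficient of $u^{4m}$ is monic of degree $m^2$ in $z$. Theorem~\ref{T1.4} applies with $\kappa=2$ and any $R<1/\lambda$, where $\lambda$ is the connective constant. So $\abs{z}=1$ is a natural boundary for all $\abs{u}<1/\lambda$ outside a set of capacity zero.
\qed
\end{example}

\section{Contours}\label{s3}

In this section, we recall the contour representation of \eqref{1.2}, in the precise form we need, and use it to control $p$ on $\overline\bbD$ for real $u$.

For finite $A\subset\bbZ^d$, let $[A]$ be the union of the closed unit cubes centered at the points of $A$. Its boundary consists of $\abs{\partial A}$ unit faces. A \emph{contour} $\gamma$ is a nonempty boundary of this kind which is connected as a subset of $\bbR^d$. We write $V(\gamma)$ for the set with $\gamma=\partial[V(\gamma)]$, $v(\gamma)=\abs{V(\gamma)}$, and $\abs{\gamma}$ for the number of faces. Taking the connected components of $\partial[A]$ gives a bijection between finite sets $A$ and finite families of disjoint contours. One recovers $A$ as the symmetric difference of the sets $V(\gamma)$.

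Diameters are in the $\ell^\infty$ norm. Since $[V(\gamma)]$ is connected, counting faces by slabs and by columns gives
\begin{equation}\label{3.1}
\abs{\gamma}\geq2\diam\gamma\qquad v(\gamma)\leq\tfrac12\abs{\gamma}\diam\gamma
\end{equation}

Let $V^\circ(\gamma)$ be the set of points of $V(\gamma)$ whose cubes do not meet $\gamma$. Say that $\gamma'$ is \emph{inside} $\gamma$ if it lies in the interior of $[V(\gamma)]$. The complement of this interior is connected and unbounded, so it then misses $[V(\gamma')]$. Thus $\gamma'$ is inside $\gamma$ if and only if $V(\gamma')\subset V^\circ(\gamma)$, and in that case $\diam\gamma'<\diam\gamma$. If two contours are disjoint and neither is inside the other, then the sets $[V(\gamma)]$ and $[V(\gamma')]$ are disjoint, because their intersection has empty boundary.

Given weights $K(\gamma)$ and a finite set $W$, let
\begin{equation}\label{3.2}
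\Xi_W=\sum_\Gamma\prod_{\gamma\in\Gamma}K(\gamma)
\end{equation}
summed over the families $\Gamma$ of disjoint contours with $V(\gamma)\subset W$. The weights for the Ising model are
\begin{equation}\label{3.3}
K(\gamma)=u^{\abs{\gamma}}z^{v(\gamma)}\,\frac{Z_{V^\circ(\gamma)}(z^{-1},u)}{Z_{V^\circ(\gamma)}(z,u)}
\end{equation}

\begin{lemma}\label{L3.1}
Let $W$ be a cube or a set $V^\circ(\gamma_0)$, and let $z\neq0$. If the denominators in \eqref{3.3} are nonzero whenever $V(\gamma)\subset W$, then $Z_W=\Xi_W$.
\end{lemma}

\begin{proof}
For such $W$, we have $A\subset W$ if and only if every contour of $A$ has $V(\gamma)\subset W$. Fix those contours of $A$ which are not inside any other. If $\gamma$ is one of them, then $A\cap V(\gamma)=V(\gamma)\setminus B$, where $B$ is an arbitrary subset of $V^\circ(\gamma)$. Summing over $B$ gives the factor
\[
u^{\abs{\gamma}}z^{v(\gamma)}Z_{V^\circ(\gamma)}(z^{-1},u)=K(\gamma)Z_{V^\circ(\gamma)}(z,u)
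\]
By induction on $\abs{W}$, the last partition function is $\Xi_{V^\circ(\gamma)}$. Inserting this produces each family in \eqref{3.2} exactly once.
\end{proof}

We next state the cluster expansion (\cite{KP}; see \cite[Ch.~5]{FV}). A cluster $X$ is a finite multiset of contours with connected union. Its length is $\ell(X)=\sum_{\gamma\in X}\abs{\gamma}$ and its support is $S(X)=\bigcup_{\gamma\in X}V(\gamma)$. Its weight $\Phi(X)$ is $\prod_{\gamma\in X}K(\gamma)$ times a combinatorial coefficient. There is $\tau\in(0,1)$, depending only on $d$, so that if the complex weights $K$ are translation invariant and
\begin{equation}\label{3.4}
\abs{K(\gamma)}\leq(\veps\tau)^{\abs{\gamma}}\quad\text{for all }\gamma
\end{equation}
with $0\leq\veps\leq1$, then
\begin{equation}\label{3.5}
\Xi_W=\exp\sum_{S(X)\subset W}\Phi(X)\qquad\quad \sum_{\substack{0\in S(X)\\ \ell(X)\geq m}}\abs{\Phi(X)}\leq\veps^m
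\end{equation}
(The bound for general $\veps$ and $m$ follows by homogeneity from the case $\veps=1$.) We let $\log\Xi_W$ denote the sum in the exponent, and call
\begin{equation}\label{3.6}
P=\sum_{0\in S(X)}\frac{\Phi(X)}{\abs{S(X)}}
\end{equation}
the \emph{pressure of the weights}. It obeys $\abs{P}\leq\veps$.

If $S(X)$ meets $V(\gamma)$ but is not contained in $V^\circ(\gamma)$, it contains a site whose cube meets $\gamma$. There are at most $3^d\abs{\gamma}$ such sites, so
\begin{equation}\label{3.7}
\abs{\log\Xi_{V^\circ(\gamma)}-Pv(\gamma)}\leq3^d\abs{\gamma}
\end{equation}
In the same way, $\abs{\Lambda}^{-1}\log\Xi_\Lambda\to P$ along cubes, uniformly in the weights.

From now on, we fix
\begin{equation}\label{3.8}
R=\tfrac14\,\tau\exp(-2\cdot3^d-1)\qquad\veps=\veps(u)=\frac{\abs{u}}{4R}
\end{equation}
so that $\veps<\frac14$ when $\abs{u}<R$.

\begin{lemma}\label{L3.2}
Let $0<u<R$. The weights \eqref{3.3} extend to rational functions of $z$ which obey \eqref{3.4} on $\overline\bbD$. Their pressure is continuous on $\overline\bbD$ and equals $p(z,u)$ on $\bbD$.
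\end{lemma}

\begin{proof}
The polynomial $Z_{V^\circ(\gamma)}(\,\cdot\,,u)$ has real coefficients and degree less than $v(\gamma)$. By the Lee--Yang theorem, it has no zeros in $\bbD$. So $u^{-\abs{\gamma}}K(\gamma)$ is a finite Blaschke product vanishing at $z=0$. In particular, $\abs{K(\gamma)}\leq u^{\abs{\gamma}}\leq(\veps\tau)^{\abs{\gamma}}$ on $\overline\bbD$, and \eqref{3.6} converges uniformly there. By Lemma~\ref{L3.1}, $\log\Xi_\Lambda$ is the branch of $\log Z_\Lambda$ on $\bbD$ which vanishes at $0$.
\end{proof}

\section{The Motion of the Zeros}\label{s4}

In this section, $u$ is complex with $\abs{u}<R$, and $z=e^a$. We will follow the points at which the two phases coexist, taking contours into account one size at a time.

We define open sets $U_0\supset U_1\supset\cdots$ in $\bbC^2$ and analytic functions $p_n,\Theta_n$ on $U_n$. Start with $U_0=\{(a,u)\mid\abs{u}<R\}$ and $p_0=0$. In general, $p_n(a,u)$ is the pressure of the weights which equal \eqref{3.3} when $\diam\gamma\leq n$ and vanish otherwise, and
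\begin{gather}
\Theta_n(a,u)=a+p_n(-a,u)-p_n(a,u)\label{4.1}\\
U_{n+1}=\Bigl\{(a,u)\in U_n\Bigm|\abs{\Real\Theta_n(a,u)}<\frac1{n+1}\Bigr\}\label{4.2}
\end{gather}
The following lemma shows that these definitions make sense.

\begin{lemma}\label{L4.1}
$U_n$ is invariant under $a\mapsto-a$. On $U_n$, the weights \eqref{3.3} with $\diam\gamma\leq n$ have nonzero denominators and obey \eqref{3.4}. Moreover, on $U_n$,
\begin{equation}\label{4.3}
\abs{\Theta_n-a}\leq2\veps\qquad\abs{\Theta_n-\Theta_{n-1}}\leq2\veps^{2n}\quad(n\geq1)
\end{equation}
\end{lemma}

\begin{proof}
There is nothing to prove for $n=0$, so assume the lemma for $n$. Since $\Theta_n$ is odd in $a$, the set $U_{n+1}$ is symmetric. Let $\diam\gamma=n+1$. All contours inside $\gamma$ have diameter at most $n$. So Lemma~\ref{L3.1} and \eqref{3.7} apply to the numerator and the denominator of \eqref{3.3}, and neither vanishes. On $U_{n+1}$, we get from \eqref{3.1} and \eqref{3.8} that
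\[
\abs{K(\gamma)}\leq\abs{u}^{\abs{\gamma}}\exp\bigl(v(\gamma)\Real\Theta_n+2\cdot3^d\abs{\gamma}\bigr)\leq(\veps\tau)^{\abs{\gamma}}
\]
Thus $p_{n+1}$ is a uniformly convergent sum of analytic functions on $U_{n+1}$, and $\abs{p_{n+1}}\leq\veps$. Every cluster contributing to $p_{n+1}-p_n$ has length at least $2(n+1)$, by \eqref{3.1}. Now \eqref{3.5} gives \eqref{4.3}.
\end{proof}

The sets $U_n$ shrink only like $1/n$, while the $\Theta_n$ converge geometrically. This leaves ample room to invert them. Let $S_n$ be the strip $\{w\mid\abs{\Real w}<1/(n+1)\}$.

\begin{lemma}\label{L4.2}
There are analytic functions $\alpha_n(w,u)$ on $S_n\times\{\abs{u}<R\}$ so that $(\alpha_n(w,u),u)\in U_{n+1}$ and
\begin{equation}\label{4.4}
\Theta_n(\alpha_n(w,u),u)=w
\end{equation}
For real $t$ and $n\geq1$,
\begin{equation}\label{4.5}
\abs{\alpha_n(it,u)-\alpha_{n-1}(it,u)}\leq2(n+1)\veps^{2n}
\end{equation}
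If $t$ and $u$ are both real, then $\alpha_n(it,u)$ is purely imaginary.
\end{lemma}

\begin{proof}
Take $\alpha_0(w,u)=w$. Given $\alpha_{n-1}$, the function
\[
e_n(\zeta,u)=(\Theta_n-\Theta_{n-1})(\alpha_{n-1}(\zeta,u),u)
\]
is analytic for $\zeta\in S_{n-1}$. The distance from $S_n$ to the complement of $S_{n-1}$ is $\delta_n=1/n(n+1)$. By \eqref{4.3} and $\veps<\frac14$, we have $\abs{e_n}\leq2\veps^{2n}\leq\delta_n/4$. So for $w\in S_n$, Rouch\'e's theorem shows that
\begin{equation}\label{4.6}
\zeta+e_n(\zeta,u)=w
\end{equation}
has exactly one solution in $\abs{\zeta-w}<\delta_n/2$, and that it is simple. This solution, $\psi_n(w,u)$, is therefore analytic, and $\abs{\psi_n-w}\leq2\veps^{2n}$. Put $\alpha_n(w,u)=\alpha_{n-1}(\psi_n(w,u),u)$. Then $(\alpha_n,u)\in U_n$, and \eqref{4.6} is \eqref{4.4}. Since $w\in S_n$, the point lies in $U_{n+1}$.

By \eqref{4.3} and \eqref{4.4},
\begin{equation}\label{4.7}
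\abs{\alpha_n(w,u)-w}\leq2\veps<\tfrac12
\end{equation}
for every $n$. Cauchy's estimate then gives $\abs{\partial_\zeta\alpha_{n-1}}\leq n+1$ when $\abs{\Real\zeta}\leq1/2n$. This region contains the segment from $it$ to $\psi_n(it,u)$, which proves \eqref{4.5}.

For real $u$, each $\Theta_n$ commutes with the reflection $a\mapsto-\bar a$. By the uniqueness in \eqref{4.6} and induction, so do $\psi_n$ and $\alpha_n$. Hence they preserve the imaginary axis.
\end{proof}

By \eqref{4.5}, the limit
\begin{equation}\label{4.8}
F(t,u)=\lim_{n\to\infty}\bigl(-i\alpha_n(it,u)-t\bigr)
\end{equation}
exists uniformly for real $t$ and $\abs{u}<R$. It is analytic in $u$. By \eqref{4.7}, $\abs{F}\leq\frac12$ and $F(t,0)=0$. We define $A_L(t)$ by
\begin{equation}\label{4.9}
F(t,u)=\sum_{L=1}^\infty A_L(t)u^L
\end{equation}
These functions are real, by the last statement of Lemma~\ref{L4.2}.

\begin{proof}[Proof of Theorem~\ref{T1.5}, parts {\rm(i)} and {\rm(iii)}]
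Part (i) is Cauchy's estimate. Let $0<u<R$. The continuous extension of $p$ is given by Lemma~\ref{L3.2}. Since $\Theta_n$ preserves the imaginary axis, induction shows that $(i\theta,u)\in U_n$ for all $n$ and all real $\theta$. By Lemma~\ref{L3.2} and \eqref{3.5},
\[
\abs{p_n(i\theta,u)-p(e^{i\theta},u)}\leq\veps^{2n+2}
\]
As $p(e^{-i\theta},u)$ is the conjugate of $p(e^{i\theta},u)$, we see that $\Theta_n(i\theta,u)\to iN_u(\theta)$ uniformly in $\theta$. Now put $w=it$ in \eqref{4.4} and let $n\to\infty$. Since $N_u$ is continuous, we obtain \eqref{1.6}.
\end{proof}

\section{Cubical Droplets}\label{s5}

In this section, we prove part (ii) of Theorem~\ref{T1.5}. Let $D(L)=(L/2d)^\kappa$. The Loomis--Whitney inequality \cite{LW} bounds $\abs{A}^{d-1}$ by the product of the sizes of the $d$ coordinate projections of $A$. The sum of these sizes is at most $\abs{\partial A}/2$. So
\begin{equation}\label{5.1}
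\abs{A}\leq D(\abs{\partial A})
\end{equation}
with equality for cubes. Because $\kappa>1$, we have
\begin{equation}\label{5.2}
D(L_0)+\dots+D(L_j)<D(L_0+\dots+L_j)
\end{equation}
whenever $j\geq1$ and all $L_i\geq1$. This strict inequality is what protects the top coefficient from cancellation.

\begin{lemma}\label{L5.1}
There are real polynomials $P_L$, of degree at most $D(L)$, so that for $L\leq n$ and $\abs{\Real a}<1/n$, the coefficient of $u^L$ in $p_n(a,u)$ is $P_L(e^a)$. If $L=2dm^{d-1}$, the coefficient of $z^{m^d}$ in $P_L$ is at least $1$.
\end{lemma}

\begin{proof}
Let $P_{L,\Lambda}(z)$ be the coefficient of $u^L$ in
\begin{equation}\label{5.3}
\log Z_\Lambda=\sum_{j=1}^\infty\frac{(-1)^{j+1}}{j}(Z_\Lambda-1)^j
\end{equation}
By \eqref{5.1} and \eqref{5.2}, this is a real polynomial of degree at most $D(L)$, and the terms with $j\geq2$ contribute only to degrees strictly less than $D(L)$. If $L=2dm^{d-1}$, then $D(L)=m^d$. So the coefficient of $z^{m^d}$ is the number of sets $A\subset\Lambda$ with $\abs{A}=m^d$ and $\abs{\partial A}=L$. Among these are $\abs{\Lambda}(1-o(1))$ cubes of side $m$.

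Since $\Theta_k(a,0)=a$ for all $k$, the point $(a,0)$ lies in the open set $U_n$ when $\abs{\Real a}<1/n$. Fix such an $a$ and a cube $\Lambda$. The denominators in \eqref{3.3} equal $1$ at $u=0$, so Lemma~\ref{L3.1} holds for small $u$, and $K(\gamma)=O(u^{\abs{\gamma}})$. By \eqref{3.1}, dropping the contours of diameter greater than $n$ changes $\log Z_\Lambda$ by $O(u^{2n+2})$. After they are dropped, $\abs{\Lambda}^{-1}\log\Xi_\Lambda\to p_n$ uniformly on $U_n$. Hence, for $L\leq n$, $\abs{\Lambda}^{-1}P_{L,\Lambda}(e^a)$ converges to the coefficient of $u^L$ in $p_n(a,u)$. Polynomials of bounded degree which converge on an open set converge coefficientwise, and we take $P_L$ to be the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.5}, part {\rm(ii)}]
Set
\begin{equation}\label{5.4}
B_L(\theta)=i\bigl(P_L(e^{i\theta})-P_L(e^{-i\theta})\bigr)
\end{equation}
a trigonometric polynomial of degree at most $D(L)$. Fix a real $t$. By Lemma~\ref{L5.1}, for complex $\theta$ near $t$ and small $u$,
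\[
-i\Theta_n(i\theta,u)=\theta+\sum_{L=1}^nB_L(\theta)u^L+O(u^{n+1})
\]
By \eqref{4.5}, $-i\alpha_n(it,u)=t+F(t,u)+O(u^{2n+2})$. Insert these in \eqref{4.4}, with $n\geq L$, and compare the coefficients of $u^L$. The result is
\begin{equation}\label{5.5}
A_L=-B_L-\sum_{j\geq1}\frac1{j!}\sum_{\substack{L_0+\dots+L_j=L\\ L_0,\dots,L_j\geq1}}B_{L_0}^{(j)}A_{L_1}\cdots A_{L_j}
\end{equation}
It follows by induction, using \eqref{5.2}, that $A_L$ is a trigonometric polynomial of degree at most $D(L)$, and that the double sum has degree strictly less than $D(L)$. So for $L=2dm^{d-1}$, the coefficient of $e^{im^dt}$ in $A_L$ is $-i$ times the coefficient of $z^{m^d}$ in $P_L$. Its modulus is at least $1$.
\end{proof}

\section{The Natural Boundary}\label{s6}

It remains to pass from $F$ back to the pressure. We need one more fact about Gevrey classes. For $s\geq1$, if a real $G^s$ function has nonvanishing derivative, then its inverse function is also $G^s$ \cite{Kom}.

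\begin{proof}[Proof of Theorem~\ref{T1.3}]
Choose $u_0\in(0,R)$ so that
\begin{equation}\label{6.1}
\sum_{L=1}^\infty D(L)\Bigl(\frac{u_0}{R}\Bigr)^L\leq\frac12
\end{equation}
and define $\beta_0$ by $u_0=e^{-2\beta_0}$. Let $0<u<u_0$ and $\theta_u(t)=t+F(t,u)$. By Theorem~\ref{T1.5} and Bernstein's inequality, $\norm{A_L'}_\infty\leq D(L)R^{-L}$, so $\frac12\leq\theta_u'\leq\frac32$. The frequency $n$ occurs in $A_L$ only if $L\geq2d\abs{n}^{1/\kappa}$. Hence the $n$-th Fourier coefficient of $F(\,\cdot\,,u)$ is
\[
O\bigl((u/R)^{2d\abs{n}^{1/\kappa}}\bigr)
\]
Thus $\theta_u$ is a $G^\kappa$ diffeomorphism of $\bbR$. By \eqref{1.6}, its inverse is $N_u$, so $N_u\in G^\kappa(\bbR)$ and $N_u'>0$.

By \eqref{1.3}, $p(z,u)=-\sum_{n\geq1}c_nz^n/n$, where $c_n=\int e^{-in\theta}\,d\mu_u$. So \eqref{1.5} shows that $N_u'$ has the Fourier series $1+2\Real\sum_{n\geq1}c_ne^{in\theta}$. This means that
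\begin{equation}\label{6.2}
d\mu_u=g_u\,d\theta\qquad g_u=\frac{N_u'}{2\pi}
\end{equation}
which proves the first assertion.

By parts (i) and (ii) of Theorem~\ref{T1.5}, $F$ obeys the hypotheses of Theorem~\ref{T1.4}. Let $E$ be the set of $\beta>\beta_0$ for which $e^{-2\beta}$ lies in the exceptional set of that theorem. Since $\beta\mapsto e^{-2\beta}$ is locally conformal, $E$ has capacity zero. Suppose that $g_u\in G^s(J)$ for some interval $J$ and some $s<\kappa$. Then $N_u\in G^s(J)$, so its inverse $\theta_u$, and with it $F(\,\cdot\,,u)$, lies in $G^s(N_u(J))$. Therefore $\beta\in E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Let $\beta>\beta_0$, and suppose that $p(\,\cdot\,,u)$ continues analytically across an arc of the unit circle. Then \eqref{1.5} and \eqref{6.2} show that $g_u$ is real analytic on that arc. Since $1<\kappa$, Theorem~\ref{T1.3} implies that $\beta\in E$.
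\end{proof}

\end{document}
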